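\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\CI}{C^\infty}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sF}{\mathsf F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[X-ray transforms, convexity and $C^{1,1}$ metrics]{Stable inversion
of the geodesic X-ray transform under convexity, at the optimal
regularity of the metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
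\subjclass{53C65, 35R30, 35Q49}

\begin{abstract}
In dimension at least three, a function with strictly convex level sets
suffices for the stable inversion of the geodesic X-ray transform of a
$C^{1,1}$ metric. We prove this locally and globally, with the sharp
gain of half a derivative. Conjugate points, and critical points of the
function, are allowed. The regularity is optimal: the estimate can fail
if the Christoffel symbols are allowed any modulus of continuity weaker
than Lipschitz.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how regular a metric has to be for convexity
to give a stable inversion of its X-ray transform. Let $M$ be a compact
smooth domain in a smooth $n$-manifold $\tilde M$, and let $g$ be a
$C^{1,1}$ Riemannian metric, so that the geodesic flow is locally
Lipschitz. We identify $S\tilde M$ with the smooth bundle of directions.
For $f$ supported in $M$ the X-ray transform is
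$$
If(\beta)=\int f(\gamma_\beta(t))\,dt,\qquad \beta\in S\tilde M,
$$
with $\gamma_\beta$ the unit speed geodesic with initial data $\beta$. A
function $x\in\CI(\tilde M)$ has {\em strictly convex level sets} if
\begin{equation}\label{eq:convex}
dx(v)=0,\ v\neq0\ \Longrightarrow\ \nabla^2x(v,v)>0.
\end{equation}
We do not require $dx\neq0$.

For smooth metrics and $n\geq3$, Uhlmann and Vasy \cite{UV} inverted $I$
in a small cap at a strictly convex boundary point, and deduced global
injectivity by layer stripping; see also \cite{PSUZ}. Vasy
\cite[Theorem~1.1 and Corollary~1.1]{Vasy} inverted a semiclassical
normal operator in one step and obtained
$\|f\|_{H^s}\leq C\|If\|_{H^{s+1/2}}$ for all $s$. He assumes that $g$ is
smooth, that $dx\neq0$, and that no point is conjugate to a point at which
a geodesic is tangent to a level set. For simple metrics the sharp
estimate is studied in \cite{AS}. Recent preprints \cite{TwoLocal,Surfaces}
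extend the uniqueness theorems of the smooth theory to surfaces and to
tensors. On surfaces, however, conjugate points rule out such estimates
\cite{MSU}.

Less is known for rough metrics. On simple $C^{1,1}$ manifolds, Ilmavirta
and Kykk\"anen \cite{IK} proved injectivity on Lipschitz functions.
Injectivity on $L^2$ was proved for simple $C^{n+8}$ metrics in
\cite{IKL}, and on $L^p$, $p>1$, for simple $C^{5,\alpha}$ metrics by
Kirkkopelto, Manu and Salo \cite{KMS}. Under convexity, de Hoop and
Ilmavirta \cite{dHI} treated piecewise $C^{1,1}$ metrics with spherical
symmetry, and Eptaminitakis and Graham \cite{EG} extended \cite{UV} to
certain $C^1$ connections arising from asymptotically hyperbolic spaces.

Our first theorem gives the sharp estimate with none of the three
assumptions of \cite{Vasy} listed above. Write $\dot H^s(M)$ for the
elements of $H^s(\tilde M)$ supported in $M$; norms on open sets are
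restriction norms. When $\pa M$ is strictly convex we take $\tilde M$ to
be $M$ together with a thin open collar, and $M'\Subset\tilde M$ to be $M$
together with a thinner one.

\begin{thm}\label{thm:main}
Let $n\geq3$, let $g$ be $C^{1,1}$, and suppose that \eqref{eq:convex}
holds on $M$. Then the X-ray transform is injective on $L^2(M)$. If
$\pa M$ is strictly convex and $-3/2\leq s\leq1/2$, then
\begin{equation}\label{eq:main}
C^{-1}\|f\|_{H^s}\leq\|If\|_{H^{s+1/2}(SM')}\leq C\|f\|_{H^s},
\qquad f\in\dot H^s(M).
\end{equation}
\end{thm}

The range of $s$ is $|s+1/2|\leq1$, which is the natural one for a
Lipschitz flow. We do not describe a normal operator as a
pseudodifferential operator, but invertibility survives. Indeed,
\eqref{eq:main} and the Lax--Milgram lemma give:

\begin{cor}
Under the hypotheses of \eqref{eq:main}, $I$ has a bounded left inverse
$H^{s+1/2}(SM')\to\dot H^s(M)$. With the adjoint taken in $L^2(SM')$, the
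normal operator $I^*I:\dot H^{-1/2}(M)\to H^{1/2}(M^\circ)$ is an
isomorphism.
\end{cor}

Theorem~\ref{thm:main} follows from a local estimate, in which $M$ may be
any compact set. Suppose that \eqref{eq:convex} holds on $\tilde M$. We
label geodesics by their points of tangency to the level sets, which form
the hypersurface
$$
\Sigma=\{(z,v)\in S\tilde M:\ dx(v)=0\}.
$$
A geodesic may now return to $M$, so we cut it at points outside $M$.
Take finitely many $\chi_i\in\CI_c(\Sigma)$ whose sum is $1$ near
$\Sigma|_M$, and times $t_i^-<0<t_i^+$ such that $\gamma_\beta(t_i^\pm)$ is
defined and lies outside $M$ for $\beta\in\supp\chi_i$. Such choices
exist, and any of them will do. Put
$$
I'f(\beta)=\sum_i\chi_i(\beta)\int_{t_i^-}^{t_i^+}f(\gamma_\beta(t))\,dt,
\qquad\beta\in\Sigma.
$$
This is determined by the integrals of $f$ over the components of
geodesics in $M$.

\begin{thm}\label{thm:local}
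Let $n\geq3$, let $g$ be $C^{1,1}$, let $M\subset\tilde M$ be compact, and
suppose that \eqref{eq:convex} holds on $\tilde M$. For $c<c'$ and
$-3/2\leq s\leq1/2$,
$$
\|f\|_{H^s(\{x>c'\})}\leq C\|I'f\|_{H^{s+1/2}(\Sigma\cap\{x>c\})},
\qquad f\in\dot H^s(M).
$$
\end{thm}

The geodesics on the right stay in $\{x>c\}$. Hence, after cutting $f$ off
just below the level $c$ and shrinking $\tilde M$, one needs
\eqref{eq:convex} only on $M\cap\{x\geq c\}$. This covers the caps of
\cite{UV}, with no condition on their depth.

Condition \eqref{eq:convex} makes sense for $C^1$ metrics, and it is open
in the $C^1$ topology. Nevertheless $C^{1,1}$ is the exact threshold for
\eqref{eq:main}, even among metrics whose geodesics are unique.

\begin{thm}\label{thm:sharp}
Let $M$ be the closed unit ball of $\RR^n$, $M'$ a larger ball and
$x=|z|^2$. In each case below there is a metric $g$ with the stated
property which is conformally Euclidean, is arbitrarily $C^1$ close to the
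Euclidean metric, and has a unique geodesic with given initial data.
\begin{enumerate}
\item Given a concave modulus of continuity $\omega$ with
$\omega(t)/t\to\infty$ as $t\to0$, the first derivatives of $g$ have
modulus $\omega$, and no estimate
$\|f\|_{H^{-1/2}}\leq C\|If\|_{L^2(SM')}$ holds on $\CI_c(M^\circ)$.
\item The metric is locally in $W^{2,p}$ for all $p<\infty$, and for no
integer $m\geq0$ and no $\theta\in(0,1]$ does an estimate
$\|f\|_{H^{-m}}\leq C\|If\|_{L^\infty}^\theta\|f\|_{C^m}^{1-\theta}$ hold
on $\CI_c(M^\circ)$.
\end{enumerate}
\end{thm}

We do not know whether injectivity alone persists below $C^{1,1}$.

We take the parabolic scaling along the level sets from \cite{UV,Vasy},
as well as the use of a weight decaying rapidly at $x=c$. In place of a
parametrix we construct invariant functions of the geodesic flow. On a
small cell the geodesic equation is a small Lipschitz perturbation of
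that of straight lines. The two X-ray transforms need not be close in
norm. We show, however, that each invariant function of the straight flow
can be replaced by one of the geodesic flow with nearly the same {\em
velocity averages}, in the sharp norm. The proof uses positive commutators
of the kind introduced for averaging lemmas by Ars\'enio and Lerner
\cite{AL} and by Jabin, Lin and Tadmor \cite{JLT}. For straight lines we
invert hyperplane by hyperplane, a classical idea (compare \cite{Finch});
this is where $n\geq3$ is used.

Section~\ref{sec:transport} contains the analysis of the transport
equation. Section~\ref{sec:X-ray} applies it to prove
Theorems~\ref{thm:main} and \ref{thm:local}, and Section~\ref{sec:sharp}
proves Theorem~\ref{thm:sharp}.

\section{The transport equation}\label{sec:transport}

Fix $T\geq1$, $J=[-T,T]$ and $q\in[-1,1]$, and put $p=q+1/2$. On
$J_t\times\RR^d_y\times\RR^d_v$ let
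$$
X_0=\pa_t+v\cdot\nabla_y,\qquad X=X_0+\sF,\qquad
\sF=F(t,y,v)\cdot\nabla_v.
$$
Here $F$ is real and, for some $0<\ep\leq1$ and all $\alpha$,
\begin{equation}\label{eq:F}
\|\pa_v^\alpha F\|_{\Lip}\leq C_\alpha\ep.
\end{equation}
The Lipschitz norm includes the supremum. Constants in this section are
independent of $\ep$. All solutions that we use have data in $H^1$ and
sources in $L^2(J;H^1)$, so they lie in $L^\infty(J;H^1)$.

A hat denotes the Fourier transform in $(y,v)$, with dual variables
$(\eta,k)$; it turns $X_0$ into $\pa_t-\eta\cdot\nabla_k$. We identify
Fourier multipliers with their symbols, and set
$$
\Lambda=(1+|\eta|^2+\ep|k|^2)^{1/2},\qquad
\|u\|_q=\|\Lambda^qu\|_{L^2(\RR^{2d})}.
$$
Up to normalization this is the $H^q$ norm in the variables
$(y,v')=(y,\ep^{-1/2}v)$. In particular, multiplication by $b$ has norm
$O(\|b\|_{\Lip})$ for $\|\cdot\|_q$.

We use the commutator theorem of Calder\'on and Coifman--Meyer
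\cite{Calderon,CM}; see also \cite[\S3.6]{Taylor}. It states that if $a$
is a multiplier in $S^1_{1,0}$, then
$\|[a,b]\|_{L^2\to L^2}\leq C\|b\|_{\Lip}$, with $C$ bounded by a symbol
seminorm of $a$. Since $[a,b\pa_j]=[a\pa_j,b]-a\circ(\pa_jb)$, the same
bound holds for $[a,b\pa_j]$ when $a\in S^0_{1,0}$. Our commutants are
$$
m_R=\frac{\eta\cdot k}{\Lambda(R^2+|k|^2)^{1/2}},\qquad R\geq1.
$$
Note that $|m_R|\leq1$.

\begin{lemma}\label{lemma:comm}
The operators $[m_R,\sF]$ and $\cE=\Lambda^qX\Lambda^{-q}-X$ are
$O(\ep^{1/2})$ on $L^2(\RR^{2d})$, uniformly in $t$ and $R$.
\end{lemma}

\begin{proof}
In the variables $(y,v')$, the coefficients of $\sF$ and its divergence
have Lipschitz norm $O(\ep^{1/2})$. Thus
$[\eta_j/\Lambda,\sF]=O(\ep^{1/2})$. Working in $v$ for fixed $y$, we get
$[k_j(R^2+|k|^2)^{-1/2},\sF]=O(\ep)$. The first claim follows.

The contribution of $X_0$ to $\cE$ is
$q\ep\,\eta\cdot k/\Lambda^2=O(\ep^{1/2})$. By the commutator theorem,
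$[\Lambda^\zeta,\sF]\Lambda^{-\zeta}$ is $O(\ep^{1/2})$ on the lines
$\operatorname{Re}\zeta=0$ and $\operatorname{Re}\zeta=1$, with polynomial
growth in $\zeta$. The three lines theorem gives the claim for
$0\leq q\leq1$. For $q<0$ take adjoints, using $\sF^*=-\sF-\dv_vF$ and the
Lipschitz bound on $\dv_vF$.
\end{proof}

Below, $L^2$ norms and integrals of hatted functions are over
$J\times\RR^{2d}$. Define
\begin{align*}
\|u\|_{\cY}&=\sup_t\|u(t)\|_q+\sup_{R\geq1}
\big\|1_{|k|\leq R}(1+|\eta|/R)^{1/2}\Lambda^q\hat u\big\|_{L^2},\\
[u]_q&=\big\|\la k\ra^{-3}\la\eta\ra^{p}\hat u\big\|_{L^2}.
\end{align*}
Since $\la\eta\ra^q\leq\la k\ra\Lambda^q$, a dyadic decomposition in $k$
gives
\begin{equation}\label{eq:tail}
[u]_q\lesssim\|u\|_\cY,\qquad
[1_{|k|>R}\,u]_q\lesssim R^{-3/2}\|u\|_\cY.
\end{equation}

\begin{lemma}\label{lemma:energy}
Let $Xu=S$ and $U=\Lambda^qu$. For $R\geq1$ and either sign,
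\begin{equation}\label{eq:morawetz}
\int_{|k|\leq R}\frac{|\eta|^2}{R\Lambda}|\hat U|^2\lesssim
\|u(\mp T)\|_q^2+\int(1\pm m_R)|\hat U||\Lambda^q\hat S|
+\ep^{1/2}\sup_t\|u(t)\|_q^2.
\end{equation}
If $S=S_1+S_2$ with $\hat S_2$ supported in $|k|\leq L$, where $L\geq1$,
then for any $t_0\in J$,
\begin{equation}\label{eq:Y}
\|u\|_\cY\lesssim\|u(t_0)\|_q+\|\Lambda^q\hat S_1\|_{L^2}
+\|(1+|\eta|/L)^{-1/2}\Lambda^q\hat S_2\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $XU=\Lambda^qS-\cE U$. For $a=1$ or $a=1\pm m_R$,
Lemma~\ref{lemma:comm} gives
\begin{equation}\label{eq:identity}
\frac{d}{dt}\la aU,U\ra=-\la(\eta\cdot\nabla_ka)U,U\ra
+2\operatorname{Re}\la aU,\Lambda^qS\ra+O(\ep^{1/2})\|U\|^2.
\end{equation}
Moreover,
\begin{align*}
\eta\cdot\nabla_km_R
&=\frac{|\eta|^2(R^2+|k|^2)-(\eta\cdot k)^2}{\Lambda(R^2+|k|^2)^{3/2}}
-\frac{\ep(\eta\cdot k)^2}{\Lambda^3(R^2+|k|^2)^{1/2}}\\
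&\geq\frac{R^2|\eta|^2}{\Lambda(R^2+|k|^2)^{3/2}}-\ep^{1/2}.
\end{align*}
Integrating \eqref{eq:identity} and using $0\leq a\leq2$ proves
\eqref{eq:morawetz}. To justify the calculation, approximate $U(0)$ and
$XU$ in $L^2$ by smooth functions, solve the transport equation with
these data, and use Fatou's lemma.

With $a=1$, Gronwall's inequality bounds $\sup_t\|u\|_q^2$ by a multiple
of $\|u(t_0)\|_q^2+\int|\hat U||\Lambda^q\hat S|$. This also controls the
region $|\eta|\leq R$ in $\|u\|_\cY^2$. In the region
$|\eta|\geq R\geq|k|$ we have $\Lambda\leq2|\eta|$, and
\eqref{eq:morawetz} applies. Thus
$\|u\|_\cY^2\lesssim\|u(t_0)\|_q^2+\int|\hat U||\Lambda^q\hat S|<\infty$,
and Cauchy--Schwarz gives \eqref{eq:Y}.
\end{proof}

The following approximation result is the main analytic step.

\begin{prop}\label{prop:shadow}
Let $O\subset\RR^{2d}$ be open and $O_0\subset O$ compact. Suppose that
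$X_0\psi_0=0$, with $\psi_0(0)$ smooth and supported in $O_0$. Then there
is $\psi$ with $X\psi=0$, with $\psi(0)$ supported in a fixed compact
subset of $O$, and with
$$
\|\psi(0)\|_q\lesssim\|\psi_0(0)\|_q,\qquad
[\psi-\psi_0]_q\lesssim\ep^{1/8}\|\psi_0(0)\|_q.
$$
\end{prop}

\begin{proof}
Normalize $\|\psi_0(0)\|_q=1$. Then $\|\psi_0\|_\cY\lesssim1$ by
\eqref{eq:Y} with $F=0$. We may assume that $\ep$ is small, since
otherwise $\psi=0$ works. Set
$$
L=\ep^{-1/4},\qquad R=\ep^{-1/12}.
$$
Write $k=k^\parallel\eta/|\eta|+k^\perp$ with $k^\perp\perp\eta$, and let
$\chi\in\CI_c((-2,2))$ equal $1$ on $[-1,1]$. Define
$$
\hat u_0=\Big(1_{|\eta|\leq L^2}1_{|k+t\eta|\leq2TL^2}
+1_{|\eta|>L^2}1_{|k^\perp|\leq R}\,\chi(k^\parallel/L)\Big)\hat\psi_0.
$$
Then $\hat u_0=\hat\psi_0$ for $|k|\leq R$, and $\|u_0\|_\cY\lesssim1$.
On the support of $\hat u_0$ we have $|k|\lesssim L^2$, so
$\|\sF u_0\|_q\lesssim\ep L^2=\ep^{1/2}$. All the indicator functions
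commute with $X_0$. Hence $X_0u_0=S_++S_-$, where
$$
\hat S_\pm=-1_{|\eta|>L^2}1_{|k^\perp|\leq R}1_{\mp k^\parallel>0}\,
\frac{|\eta|}{L}\,\chi'(k^\parallel/L)\,\hat\psi_0.
$$
These sources are supported in $|k|\leq3L$, and
\begin{equation}\label{eq:source}
\|(1+|\eta|/L)^{-1/2}\Lambda^q\hat S_\pm\|_{L^2}
\lesssim\|\psi_0\|_\cY\lesssim1.
\end{equation}
We solve each source away in the time direction in which the free flow
moves it away from $k=0$. Thus let
$$
Xu_\pm=S_\pm,\quad u_\pm(\mp T)=0;\qquad Xu_1=\sF u_0,\quad u_1(0)=0.
$$
Then $\psi'=u_0-u_+-u_--u_1$ satisfies $X\psi'=0$. By \eqref{eq:Y},
$\|u_\pm\|_\cY\lesssim1$ and $\|u_1\|_\cY\lesssim\ep^{1/2}$.

We claim that $U_\pm=\Lambda^qu_\pm$ is small in $|k|\leq R$. On the
support of $\hat S_\pm$,
$$
\frac{|\eta|}{\Lambda}=1+O(L^{-4}),\qquad
\frac{k^\parallel}{(R^2+|k|^2)^{1/2}}=\mp1+O(R^2/L^2),
$$
so $1\pm m_R=O(R^2/L^2)$ there. Now \eqref{eq:morawetz} and
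\eqref{eq:source} give
$$
\int_{|k|\leq R,\ |\eta|\geq1}\la\eta\ra|\hat U_\pm|^2
\lesssim R\,(R^2/L^2+\ep^{1/2})\lesssim\ep^{1/4},
$$
since $\Lambda$ is comparable to $\la\eta\ra$ for $|k|\leq R$. For
$|\eta|\leq1$ use the multiplier $P=\chi(|\eta|)\chi(|k|/L)$. It
annihilates $S_\pm$, so
$$
X_0PU_\pm=[X_0,P]U_\pm-P\sF U_\pm-P\cE U_\pm
=O(L^{-1}+\ep L+\ep^{1/2})
$$
in $L^\infty(J;L^2)$. Hence $PU_\pm=O(\ep^{1/4})$ in that space. Together
these bounds show that $[1_{|k|\leq R}(\psi'-\psi_0)]_q\lesssim\ep^{1/8}$.
By \eqref{eq:tail}, the region $|k|>R$ contributes
$O(R^{-3/2})=O(\ep^{1/8})$. Thus $[\psi'-\psi_0]_q\lesssim\ep^{1/8}$.

It remains to arrange the support. Let $X_0\vartheta=0$, with
$\vartheta(0)\in\CI_c(O)$ equal to $1$ on $O_0$. Solve
$Xu_2=(\sF\vartheta)\psi'$ with $u_2(0)=0$, so that
$\|u_2\|_\cY\lesssim\ep$, and put $\psi=\vartheta\psi'-u_2$. Then
$X\psi=0$, $\psi(0)=\vartheta(0)\psi'(0)$, and
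$\psi-\psi_0=\vartheta(\psi'-\psi_0)-u_2$. Multiplication by $\vartheta$
is bounded for $[\cdot]_q$ by Peetre's inequality, which finishes the
proof.
\end{proof}

We now pass to the velocity averages $A_Wu(t,y)=\int Wu\,dv$. For
$j=0,1,2$, let $\cW^j$ consist of the functions $W$ supported in a fixed
compact subset of $(-T,T)\times\RR^{2d}$ such that
$\pa_{t,y}^\alpha\pa_v^{\alpha'}W\in L^\infty$ for $|\alpha|\leq j$ and all
$\alpha'$.

\begin{lemma}\label{lemma:average}
Let $X\psi=0$, $X_0\psi_0=0$, $u=\psi-\psi_0$ and $W\in\cW^2$. Then
$$
\|A_Wu\|_{H^p(\RR^{1+d})}\lesssim[u]_q+\ep\|\psi(0)\|_q,
$$
with constant bounded by a seminorm of $W$. In particular
$\|A_W\psi\|_{H^p}\lesssim\|\psi(0)\|_q$, and likewise for $\psi_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:tail} and \eqref{eq:Y}, $[\psi]_q\lesssim\|\psi(0)\|_q$, and
likewise for $\psi_0$. So the last statement follows from the first.

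Functions with $j$ bounded derivatives are multipliers on $H^\sigma$ for
$|\sigma|\leq j$. By Plancherel's theorem in $v$, for any function $w$,
\begin{equation}\label{eq:spatial}
\|A_Ww\|_{L^2_tH^\sigma_y}\lesssim[w]_q,\qquad
W\in\cW^j,\ |\sigma|\leq j,\ \sigma\leq p.
\end{equation}
From $X_0u=-\sF\psi$ we obtain
\begin{equation}\label{eq:time}
\pa_tA_Wu=-\dv_yA_{vW}u+A_{X_0W}u+A_{\dv_v(FW)}\psi.
\end{equation}
Apply \eqref{eq:spatial} with $\sigma=p$ to $A_Wu$ and $A_{vW}u$, and with
$\sigma=\min(p,1)$ to the last two terms. This gives the desired bound for
$A_Wu$ in $L^2_tH^p_y\cap H^1_tH^{p-1}_y$. That space embeds in $H^p$ if
$p\leq1$. When $q=0$, the same argument needs only $W\in\cW^1$, on taking
$\sigma=0$ in the last two terms.

If $1<p\leq3/2$, it remains to bound \eqref{eq:time} in $H^{p-1}$. The
first term on the right is bounded in
$L^2_tH^{p-1}_y\cap H^1_tH^{p-2}_y\subset H^{p-1}$, by what we have proved
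for the weight $vW$. The other two have weights in $\cW^1$, the last of
size $O(\ep)$. They are bounded in $H^{1/2}$ by the case $q=0$.
\end{proof}

\section{Local and global X-ray transform}\label{sec:X-ray}

We work under the hypotheses of Theorem~\ref{thm:local}, with $d=n-1$,
$q=-s-1/2$ and $p=-s$.

By \eqref{eq:convex}, $\Sigma$ is a smooth hypersurface transversal to the
flow. Every critical point of $x$ along a geodesic is a strict local
minimum. Hence a geodesic meets $\Sigma$ at most once, and for
$\beta\in\Sigma$ the function $x(\gamma_\beta(t))$ increases as $t$ moves
away from $0$. On a given compact set $e^{Nx}$ has positive definite
Hessian for large $N$, so every geodesic leaves that set in both
directions. In particular, the choices defining $I'$ can be made.

In coordinates $(t,y)\in\RR\times\RR^d$, a geodesic on which $t$ increases
is a graph. With $v=dy/dt$ and $e=(1,v)$, it solves
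\begin{equation}\label{eq:graph}
\frac{dv^j}{dt}=F^j(t,y,v)=-\Gamma^j(e,e)+v^j\Gamma^0(e,e).
\end{equation}
Thus $F$ is a polynomial in $v$ with Lipschitz coefficients. The Liouville
measure has a positive density which is $C^{1,1}$ in $(t,y)$ and smooth in
$v$. It is invariant, since the geodesic vector field is Lipschitz and
divergence free almost everywhere. Over a smooth transversal it is
therefore the product of arclength and a flux measure $\mu$, which has a
positive Lipschitz density.

Flow box coordinates, and Poincar\'e maps between transversals, are locally
bi-Lipschitz and respect these measures. So their Jacobians are Lipschitz,
and {\em they locally preserve $H^\sigma$ for $|\sigma|\leq1$}. We use
$\mu$ for pairings on transversals, and we pair $f$ with densities.

\begin{lemma}\label{lemma:bounded}
Let $\Sigma'$ be a smooth transversal and $\chi\in\CI_c(\Sigma')$. Suppose
that $\gamma_\beta(t^\pm)$ is defined and lies outside $M$ for
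$\beta\in\supp\chi$. Then
$f\mapsto\chi(\beta)\int_{t^-}^{t^+}f(\gamma_\beta(t))\,dt$ is bounded from
$H^s$ to $H^{s+1/2}(\Sigma')$, for $f$ supported in a small neighborhood
of $M$.
\end{lemma}

\begin{proof}
By a partition of unity we may assume that the orbit segments through
$\supp\chi$ form an embedded tube. Given $\psi\in\CI(\Sigma')$, extend
$\chi\psi$ to be constant on these segments and zero off the tube. Over a
neighborhood of $M$ the extension is a Lipschitz invariant function. The
transposed operator sends $\psi$ to the push-forward to $\tilde M$ of this
function times the Liouville measure.

A fine partition of unity on $S\tilde M$ writes the push-forward as a
finite sum of averages $A_W\tilde\psi$ with $W\in\cW^2$. Here
$X\tilde\psi=0$, with $F$ a cutoff of \eqref{eq:graph}, and $\tilde\psi(0)$
is a cutoff of the pull-back of $\chi\psi$ by a Poincar\'e map.
Lemma~\ref{lemma:average} with $\ep=1$ shows that the transpose is bounded
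from $H^q$ to $H^p$, as required.
\end{proof}

This defines $I'$ on $\dot H^s(M)$ by continuity. We write $(I')^t$ for
its transpose, multiplied by a fixed cutoff which equals $1$ near $M$ and
is supported in the neighborhood given by the lemma.

We next introduce the cells. For $z\in M$ let $b=b(z)=|dx(z)|_g$. Choose a
smooth parametrization $G_z$ of a neighborhood of $z=G_z(0)$ by
$(Y,Z)\in\RR^{n-1}\times\RR$, in which the Christoffel symbols vanish at
$0$ and
$$
x\circ G_z=x(z)+bZ+|Y|^2+b_1Z^2+O(|(Y,Z)|^3).
$$
To obtain it, start from one of finitely many fixed charts, and choose a
unit covector $dZ$ with $dx(z)=b\,dZ$. By \eqref{eq:convex} and
compactness, $\frac12\nabla^2x$ is uniformly positive on the kernel of
$dZ$. Use this form to choose the $\pa_{Y_j}$ orthonormal in the kernel,
and $\pa_Z$ orthogonal to it. A quadratic change of variables then removes
the Christoffel symbols at $0$. The maps $G_z$ and their inverses are
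defined on balls of a fixed size, and are bounded in $\CI$ uniformly in
$z$.

For small $r>0$ put
$$
h=\frac{r}{b+r},\qquad \Psi_{z,r}(Y,Z)=G_z(rY,rhZ).
$$
Then $r\lesssim h\leq1$ and $bh\leq r$. Away from critical points of $x$
this is the parabolic scaling, while at a critical point it is isotropic.
In $\CI$ on bounded sets,
$$
x_{z,r}:=r^{-2}\big(x\circ\Psi_{z,r}-x(z)\big)
=|Y|^2+\frac{bh}{r}Z+b_1h^2Z^2+O(r).
$$
Hence there is an integer $C_0\geq1$ such that
\begin{equation}\label{eq:level}
\big|x_{z,r}-|Y|^2\big|\leq C_0\qquad\text{for }|Z|\leq4,
\end{equation}
for $Y$ in any given bounded set, once $r$ is small. The constant $C_0$
does not depend on that set.

\begin{lemma}\label{lemma:cells}
Let $z'\in M$ lie in the image under $\Psi_{z,r}$ of a fixed bounded set,
and let $r/2\leq r'\leq2r$. Then $\Psi_{z',r'}^{-1}\circ\Psi_{z,r}$ and its
inverse are bounded in $\CI$ on bounded sets, uniformly for small $r$.
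\end{lemma}

\begin{proof}
We have $b'=b(z')=b+O(r)$, so $h'=r'/(b'+r')$ is comparable to $h$. Let
$G^Z$ be the last component of $G_{z'}^{-1}\circ G_z$. At the point
$G_z^{-1}(z')$,
$$
b'\,dG^Z=d(x\circ G_z)=b\,dZ+O(r).
$$
Thus $(b'+r')|\pa_YG^Z|\lesssim r$, that is, $\pa_YG^Z=O(h')$ there. It
follows that the rescaled map has bounded differential at
$\Psi_{z,r}^{-1}(z')$, a point which it sends to $0$. Its higher
derivatives are $O(r^2/(r'h'))=O(1)$. Exchanging $z$ and $z'$ gives the
claim for the inverse.
\end{proof}

Fix $f\in\dot H^s(M)$, let $B$ be the open unit ball of $\RR^n$, and set
\begin{align*}
E(a,r)&=\sup\{\|f\circ\Psi_{z,r}\|_{H^s(B)}:\ z\in M,\ x(z)\geq a\},\\
D&=\|I'f\|_{H^{s+1/2}(\Sigma\cap\{x>c\})},
\end{align*}
with $\sup\emptyset=0$. From now on in this section, $m$ denotes an
exponent depending only on $n$, which may be increased finitely many
times. We have
\begin{equation}\label{eq:crude}
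\begin{aligned}
E(a,r)&\lesssim r^{-m}\|f\|_{H^s},\\
|\la f,\Phi\ra|&\lesssim r^{-m}E(a,r)\|\Phi\|_{H^p}
\qquad\text{if }\supp\Phi\subset\{x\geq a\}.
\end{aligned}
\end{equation}
The first bound is scaling. For the second, split $\Phi$ by a partition of
unity whose scale is a small multiple of $r^2$. A piece contributes only
if its support contains some $z\in M$. In that case $x(z)\geq a$ and the
piece is supported in $\Psi_{z,r}(B)$.

We now solve the model problem. Consider oriented lines in $\RR^n$ with
direction $(\omega,\lambda)\in\sphere^{n-2}\times\RR$. For $\ell\geq1$, let
$\cL$ be the open set of those lines which have $|\lambda|<1$, meet
$\{|Y|<5\ell/2\}$, and satisfy $|Z|<2$ wherever $|Y|\leq3\ell$. Take a
finite partition of unity $\sum\rho_\iota(\omega)=1$ such that, after a
rotation of $Y$ depending on $\iota$, we have $\omega_1>1/2$ on
$\supp\rho_\iota$. For each $\iota$ we use the coordinates
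$$
t=Y_1,\qquad y=(Y_2,\dots,Y_{n-1},Z),\qquad
v=(\omega_2,\dots,\omega_{n-1},\lambda)/\omega_1.
$$
In these coordinates, functions of lines are solutions of $X_0\psi_0=0$.

\begin{lemma}\label{lemma:flat}
For $\varphi\in\CI_c(B)$ there is a smooth function $\psi_0$ of lines,
supported in a fixed compact subset of $\cL$, such that
$$
\int\psi_0(Y,Z,\omega,\lambda)\,d\omega\,d\lambda=\varphi(Y,Z)
\qquad\text{for }|Y|\leq2\ell,
$$
and $\|(\rho_\iota\psi_0)(0)\|_q\leq C_\ell\|\varphi\|_{H^p}$ uniformly in
$\ep$.
\end{lemma}

\begin{proof}
For $P\in\RR^{n-1}$ let $\varphi_P=|D_Y+PD_Z|\varphi$. This operator acts
within each hyperplane $Z-P\cdot Y=\text{const}$. As $n-1\geq2$, the
Euclidean inversion formula in these hyperplanes reads
$$
\varphi(Y,Z)=c_n\int_{\sphere^{n-2}}\int_\RR
\varphi_P(Y+\tau\omega,Z+\tau P\cdot\omega)\,d\tau\,d\omega.
$$
Average it against a smooth probability density $\varpi(P)$ supported in
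$|P|\leq1/(10\ell)$. This gives the required identity everywhere, for the
smooth function
$$
\tilde\psi_0=c_n\int_{P\cdot\omega=\lambda}\varpi(P)
\int_\RR\varphi_P(Y+\tau\omega,Z+\tau\lambda)\,d\tau\,dP.
$$
A line in its support lies in one of these hyperplanes which meets $B$. It
therefore has $|\lambda|\leq1/10$, and $|Z|\leq3/2$ wherever
$|Y|\leq3\ell$. Let $\psi_0$ be $\tilde\psi_0$ times a fixed function in
$\CI_c(\cL)$ equal to $1$ on all such lines that meet $\{|Y|\leq2\ell\}$.
The identity is unchanged for $|Y|\leq2\ell$.

By the Fourier slice theorem, the Fourier transform of
$(\rho_\iota\tilde\psi_0)(0)$ in $y$ alone is
$e(v,\eta)\hat\varphi(-v\cdot\eta,\eta)$. Here $e$ has compact support in
$v$, and $|e|+|\nabla_ve|\lesssim|\eta|$. On a bounded set of $v$, the map
$v\mapsto\tau=-v\cdot\eta$ pushes $dv$ forward to a density
$O(|\eta|^{-1})$ supported in $|\tau|\lesssim|\eta|$. Consequently
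\begin{align*}
\|(\rho_\iota\tilde\psi_0)(0)\|_{L^2_vH^q_y}
&\lesssim\|\varphi\|_{H^{q+1/2}},\\
\|(\rho_\iota\tilde\psi_0)(0)\|_{H^1}
&\lesssim\|\varphi\|_{H^{3/2}}+\|t\varphi\|_{H^{3/2}}.
\end{align*}
For $q\leq0$ the first norm dominates $\|\cdot\|_q$. For $0\leq q\leq1$
the $H^q$ norm does, and we interpolate between $q=0$ and $q=1$, after
inserting a fixed cutoff in front of $\varphi$. Finally, the cutoff to
$\cL$ is bounded for $\|\cdot\|_q$.
\end{proof}

The next estimate has a large coefficient in front of the higher levels of
$x$ and a small one in front of the lower levels. The point is that
neither $m$ nor $C_0$ depends on $K$.

\begin{prop}\label{prop:step}
For each $K\geq C_0+1$ there is $C_K$ such that
$$
E(a,r)\leq C_Kr^{-m}\big(D+E(a+Kr^2,r')\big)+C_Kr^{1/8}E(a-C_0r^2,r'')
$$
whenever $r\leq1/C_K$, $r',r''\in[r/2,2r]$ and $a-C_0r^2>c$.
\end{prop}

\begin{proof}
Constants in this proof may depend on $K$. Let $z\in M$ with $x(z)\geq a$,
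and let $\varphi\in\CI_c(B)$ with $\|\varphi\|_{H^p}=1$. We work in the
coordinates given by $\Psi_{z,r}$, identify $\varphi$ with the density
$\varphi\,|dY\,dZ|$, and estimate $\la f,\varphi\ra$. Put
$$
\ell^2=2K+C_0+1,\qquad T=4\ell,\qquad\ep=r.
$$

The rescaling multiplies each Christoffel symbol by a factor at most
$r^2/(rh)=b+r\lesssim1$. The original symbols are Lipschitz, vanish at
$0$, and are evaluated at $(rY,rhZ)$. So the rescaled ones are $O(r)$ in
Lipschitz norm on bounded sets. Hence the force \eqref{eq:graph} satisfies
\eqref{eq:F}, once it is cut off outside a large bounded set. The
Liouville measure is
$$
r^nh^2\,W_r(Y,Z,\omega,\lambda)\,dY\,dZ\,d\omega\,d\lambda,
$$
where $W_r$ is the unscaled density evaluated at
$(rY,rhZ,\omega,h\lambda)$. Let $W_0(\omega,\lambda)$ be the value of $W_r$
at $(Y,Z)=0$. On bounded sets, $W_0$ and $W_0^{-1}$ are bounded in $\CI$,
and $W_r-W_0$ is $O(r)$ in $C^{1,1}$, as are all its
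$(\omega,\lambda)$ derivatives.

Take $\psi_0$ from Lemma~\ref{lemma:flat}. Apply
Proposition~\ref{prop:shadow} to $\psi_0^\iota=\rho_\iota\psi_0/W_0$, with
$O=\cL\cap\{\omega_1>1/2\}$. We obtain invariant functions $\psi^\iota$
with
\begin{equation}\label{eq:close}
\|\psi^\iota(0)\|_q\lesssim1,\qquad
[\psi^\iota-\psi_0^\iota]_q\lesssim r^{1/8}.
\end{equation}

For $|t|\leq T$, a geodesic in the support of $\psi^\iota$ is within
$O(r)$ of a line from a fixed compact subset of $\cL$. Consider its arc
corresponding to the part $|Y|\leq3\ell$ of that line. On this arc
$|Z|<3$. By \eqref{eq:level}, $x_{z,r}\geq8\ell^2-C_0>2K$ at both ends,
while $x_{z,r}\leq7\ell^2+C_0<8\ell^2-C_0$ at some interior point. So the
arc contains the unique minimum of $x$ along the whole geodesic. Using
\eqref{eq:level} again, we conclude that
\begin{enumerate}
\item[(a)] the geodesic meets $\Sigma$ on this arc, and
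$x\geq x(z)-C_0r^2>c$ along the whole geodesic;
\item[(b)] each of its points with $x\leq x(z)+2Kr^2$ lies on the arc, in
$\{|Y|<\ell,\ |Z|<3\}$.
\end{enumerate}

By (a), we may transport the $\psi^\iota$ to $\Sigma$ and add them. This
gives a function $\psi$ compactly supported in $\Sigma\cap\{x>c\}$, and
$\|\psi\|_{H^q}\lesssim r^{-m}$. Indeed, passing from $\|\cdot\|_q$ to the
$H^q$ norm, localizing, and undoing the scaling cost fixed powers of $r$.
In unscaled coordinates the Poincar\'e maps have uniform bounds, as both
$\{t=0\}$ and $\Sigma$ are uniformly transversal to these orbits. By
Lemma~\ref{lemma:bounded}, the density $\Phi=r^{-n}h^{-2}(I')^t\psi$
satisfies
\begin{equation}\label{eq:Phi}
\|\Phi\|_{H^p}\lesssim r^{-m},\qquad|\la f,\Phi\ra|\lesssim r^{-m}D.
\end{equation}

Let $\theta=\theta_0((x-x(z))/(Kr^2))$, where $\theta_0$ is smooth, equal
to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $\theta=1$ on $B$
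by \eqref{eq:level}. Let $\theta_1(Y,Z)$ be a cutoff equal to $1$ on
$\{|Y|\leq\ell,|Z|\leq3\}$ and supported in $\{|Y|<2\ell,|Z|<4\}$. The arcs
have length $O(r)$ and lie within $O(r)$ of $z$. So for small $r$ they are
unaffected by the truncation in $I'$, and $\sum\chi_i=1$ on $\supp\psi$.
By (b) and Lemma~\ref{lemma:flat},
$$
\theta\Phi=\theta\theta_1\sum_\iota\int W_r\psi^\iota\,d\omega\,d\lambda,
\qquad
\varphi=\theta\theta_1\sum_\iota\int W_0\psi_0^\iota\,d\omega\,d\lambda.
$$
The function $\theta\theta_1$ is bounded in $\CI$ in the rescaled
coordinates. Write the difference of the integrands as
$W_r(\psi^\iota-\psi_0^\iota)+(W_r-W_0)\psi_0^\iota$. Then
Lemma~\ref{lemma:average} and \eqref{eq:close} show that
$e=\theta\Phi-\varphi$ has $H^p$ norm $O(r^{1/8})$ in these coordinates.

By (a) and \eqref{eq:level}, $e$ is supported in a bounded part of
$\{x_{z,r}\geq-C_0\}$. Split it by a partition of unity of a small fixed
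scale in $(Y,Z)$. By Lemma~\ref{lemma:cells}, a piece whose support
contains a point $z'\in M$ is supported in $\Psi_{z',r''}(B)$, and has
comparable norm in the coordinates of that cell. The other pieces pair to
zero with $f$. Hence
$$
|\la f,e\ra|\lesssim r^{1/8}E(a-C_0r^2,r'').
$$
Finally, $\varphi=\Phi-(1-\theta)\Phi-e$, and $(1-\theta)\Phi$ is supported
in $\{x\geq a+Kr^2\}$. The first two terms are estimated by
\eqref{eq:Phi} and \eqref{eq:crude}. Taking the supremum over $\varphi$
and $z$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\nu=1/(32C_0)$, and fix an even integer $K\geq2C_0$ with
$K\nu/2\geq m+1$. For a large $j_0$ and $j\in\mathbb Z$ put
$$
r_j=\frac1{\max(j,j_0)},\qquad a_j=c+\sum_{i\geq j}r_i^2,\qquad
E_j=E(a_j,r_j).
$$
If $j_0$ is large, then $1/2\leq r_i^2/r_j^2\leq2$ for $|i-j|\leq K$. Thus
$a_j+Kr_j^2\geq a_{j-K/2}$ and $a_j-C_0r_j^2\geq a_{j+2C_0}>c$.
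Proposition~\ref{prop:step} gives
\begin{equation}\label{eq:recursion}
E_j\leq C_Kr_j^{-m}(D+E_{j-K/2})+C_Kr_j^{1/8}E_{j+2C_0}.
\end{equation}
Define weights by $w_0=1$ and $w_j=r_j^\nu w_{j-1}$. Uniformly in $j$ and
$j_0$,
$$
w_j\lesssim r_j^{m+1}w_{j-K/2},\qquad w_j\lesssim r_j^{-1/16}w_{j+2C_0}.
$$
As $j\to\infty$, $w_j$ decays faster than any power of $r_j$. As
$j\to-\infty$, $a_j\to\infty$, so $E_j=0$ for $j$ below some $j_1$. By
\eqref{eq:crude}, $Q=\sup_jw_jE_j$ is therefore finite. Multiplying
\eqref{eq:recursion} by $w_j$, we get
$$
Q\leq C_K\Big(\sup_{j\geq j_1}w_jr_j^{-m}\Big)D+C_K'\,j_0^{-1/16}Q,
$$
with $C_K'$ independent of $j_0$. Fix $j_0$ so large that the last term is
at most $Q/2$. Then $Q\leq CD$. Since $a_j\to c$, some $a_j$ is less than
$c'$, and the second bound in \eqref{eq:crude} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Shrink $\tilde M$ so that \eqref{eq:convex} holds on it.
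Theorem~\ref{thm:local} with $c<c'<\min_Mx$ gives
$\|f\|_{H^s}\lesssim\|I'f\|_{H^{s+1/2}(\Sigma)}$. By Fubini's theorem,
almost every geodesic spends zero time in $\pa M$. So if $f\in L^2(M)$
integrates to zero over the maximal segments in $M$ of almost every
geodesic, then $I'f=0$, and $f=0$.

Now let $\pa M$ be strictly convex, and write $M=\{\varrho\leq0\}$ with
$\varrho$ a defining function. Along a geodesic, $\varrho$ has no local
maximum in the collar. Choose the $\chi_i$ with small supports lying over
$M'$, and the $t_i^\pm$ so that
$\varrho(\gamma_\beta(t_i^\pm))>\max(0,\varrho(\gamma_\beta(0)))$ on
$\supp\chi_i$. Then these geodesics do not meet $M$ outside
$[t_i^-,t_i^+]$, so $I'f=(\sum\chi_i)If|_\Sigma$.

In a flow box, the local $H^\sigma$ norms of an invariant function are
equivalent to those on the transversal, for $|\sigma|\leq1$. This proves
the lower bound in \eqref{eq:main}. For the upper bound, cover the closure
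of $SM'$ by finitely many flow boxes, choose $t^\pm$ in the same way for
each, and apply Lemma~\ref{lemma:bounded}.
\end{proof}

\section{Metrics below $C^{1,1}$}\label{sec:sharp}

We now prove Theorem~\ref{thm:sharp}. The metric contains thin harmonic
wells, a device used for eigenfunction estimates by Smith and Sogge
\cite{SS}. In these wells, the cancellation between conjugate points
studied in \cite{MSU} takes place on shorter and shorter scales.

Write $z=(z_1,z')\in\RR\times\RR^{n-1}$. Choose an even
$V_0\in\CI_c((-1,1))$ with $V_0(u)=u^2-1$ for $|u|\leq1/2$ and
$-3/4\leq V_0\leq0$ elsewhere. Let
$$
g=(1-V(z_1))|dz|^2,\qquad V=\sum_{j\geq3}V_j,\qquad
V_j(z_1)=\kappa_j^2\delta_j^2\,V_0\Big(\frac{z_1-2^{-j}}{\delta_j}\Big).
$$
Here $\kappa_j\geq1$, $0<\delta_j\leq2^{-j-3}$, and
$\sum\kappa_j^2\delta_j$ is as small as we wish. Then $g$ is $C^1$ close to
the Euclidean metric, so $|z|^2$ and $\pa M$ are strictly convex. In the
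parameter $t$ for which arclength is $(1-V)\,dt$, the geodesics are given
by
$$
\ddot z_1=-\tfrac12V'(z_1),\qquad z'=z_0'+t\eta,\qquad
\dot z_1^2+V(z_1)+|\eta|^2=1.
$$
They are determined by their initial data. This is clear away from
$z_1=0$, where $V$ is smooth. At $z_1=0$ with $\dot z_1\neq0$, it follows
from the first order equation given by conservation of energy. A solution
with $z_1=\dot z_1=0$ at some time has zero speed $\dot z_1$ wherever
$V=0$. It cannot cross an interval on which $V$ vanishes, and such
intervals accumulate at $0$ from both sides. So it has $z_1\equiv0$.

Fix $j$, drop it from $\kappa_j$ and $\delta_j$, and let
$u=(z_1-2^{-j})/\delta$. Take nonzero real functions
$b\in\CI_c(\{|z'|<1/2\})$ and $\chi\in\CI_c(\{1/8<|u|<1/4\})$, with $\chi$
even. Put
$$
H(u)=\chi(u)\sin(u/\delta),\qquad f_j=\frac{H(u)\,b(z')}{1-V(z_1)}.
$$
For small $\delta$ we have $\int f_jHb\,dz\gtrsim\delta$, and
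$\|Hb\|_{H^\sigma}\lesssim\delta^{1/2-2\sigma}$ for $\sigma\geq0$. Hence
\begin{equation}\label{eq:fj}
\|f_j\|_{H^{-\sigma}}\geq c_\sigma\delta^{2\sigma+1/2},\qquad
\|f_j\|_{C^m}\leq C_m\delta^{-2m}.
\end{equation}

\begin{lemma}\label{lemma:well}
For every integer $N\geq1$, $|If_j|\leq C_N\delta^N$ outside a set of
geodesics whose measure in $SM'$ is $O(\kappa\delta^2)$. On that set,
$|If_j|\leq C_N\delta^{1/2}\kappa^{-N}$. The constants do not depend on
$j$ or on the parameters of the wells.
\end{lemma}

\begin{proof}
Consider a geodesic meeting $\supp f_j$, and write
$\dot z_1^2+V=\kappa^2\delta^2e$. Then $e\geq-1$, so $|\eta|^2\leq2$, and
$|\eta|\geq1$ if $e\leq0$. We have
$$
If_j=\int H(u(t))\,b(z_0'+t\eta)\,dt,\qquad
\dot u^2=\kappa^2(e+1-u^2)\quad\text{for }|u|\leq1/2.
$$

Suppose that $e>-3/4$. On each passage through $|u|\leq1/4$ we have
$|\dot u|\gtrsim\kappa$. With $u$ as the variable of integration, the
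passage contributes $\kappa^{-1}$ times the integral of $\sin(u/\delta)$
against an amplitude bounded in $\CI_c$. This is
$O(\kappa^{-1}\delta^N)$. If $e>0$ there is only one passage, since
$V\leq0$. If $e\leq0$, each passage takes time $\gtrsim\kappa^{-1}$ and
$|\eta|\geq1$, so only $O(\kappa)$ passages meet $\supp b$. In both cases
$If_j=O(\delta^N)$.

Suppose that $e\leq-3/4$. Then $u=A\cos\kappa(t-t_0)$ with
$1/8\leq A\leq1/2$. Such geodesics have $|z_1-2^{-j}|\leq\delta$ and
$|\dot z_1|\leq\kappa\delta$, so they occupy a set of measure
$O(\kappa\delta^2)$ in $SM'$. As $H$ is odd, $\tau\mapsto H(A\cos\tau)$ has
mean zero. Its integral over any subinterval of a period is
$O(\delta^{1/2})$ by van der Corput's lemma, because
$|(A\cos\tau)''|\geq1/8$ on its support. Its successive periodic
primitives of mean zero are therefore $O(\delta^{1/2})$. Integrating by
parts $N$ times in $t$ gives $If_j=O(\delta^{1/2}\kappa^{-N})$.
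\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For (1), take $\kappa_j=j$. By the concavity of $\omega$,
$$
|V_j'(a)-V_j'(a')|\leq C\kappa_j^2\min(|a-a'|,\delta_j)
\leq C\kappa_j^2\frac{\delta_j}{\omega(\delta_j)}\,\omega(|a-a'|).
$$
Since $\delta/\omega(\delta)\to0$, we may choose the $\delta_j$ so small
that $V'$ has modulus $\omega$. By Lemma~\ref{lemma:well} and
\eqref{eq:fj},
$$
\|If_j\|_{L^2(SM')}\lesssim\kappa_j^{-1/2}\delta_j^{3/2}+\delta_j^2,
\qquad\|f_j\|_{H^{-1/2}}\gtrsim\delta_j^{3/2}.
$$
The ratio of these norms tends to zero.

For (2), take $\kappa_j=\delta_j^{-1/j}$. Then
$\kappa_j^2\delta_j\leq\delta_j^{1/3}$, and
$\|V_j\|_{W^{2,p}}\lesssim\delta_j^{1/p-2/j}$, which is summable for every
finite $p$. By Lemma~\ref{lemma:well} with $N=j^2$, we have
$\|If_j\|_{L^\infty}\leq\delta_j^j$ if $\delta_j$ is chosen small enough.
By \eqref{eq:fj}, an estimate as in (2) would imply
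$\delta_j^{2m+1/2}\lesssim\delta_j^{j\theta-2m}$ for all $j$. This is false
for large $j$.
\end{proof}

\end{document}
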